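\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sim}{\operatorname{Sim}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\FF}{\mathbb{F}}

\title[Stable Invariance of Local Simple Modules]{Stable Invariance of the Local Simple Modules of a Block}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every stable equivalence of Morita type between blocks of finite groups preserves the number of simple modules of the local block attached to each point of the support variety. Nothing is assumed about the source of the bimodule. It follows that a rank-weighted form of the Kn\"orr--Robinson alternating sum is a stable invariant of all blocks. We deduce the Auslander--Reiten conjecture on the number of simple modules for a class of blocks whose defect groups have unbounded rank and derived length.

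The main tool is a substitute modulo $p$ for the Brauer construction. It is defined on all bimodules that are projective on both sides, and its functoriality is proved by a deformation argument. The appendix contains the Euler characteristic computation that leads from local to global information.
\end{abstract}

\maketitle

The Auslander--Reiten conjecture predicts that stably equivalent algebras have the same number of non-projective simple modules \cite{ARS}. It is known for algebras of finite representation type \cite{MV}, for special biserial algebras \cite{AZ}, and for stable equivalences of Morita type between tame blocks \cite{ZZ}. For blocks with arbitrary defect groups it is open, even for the stable equivalences of Morita type introduced by Brou\'e \cite{Bro}.

Such an equivalence preserves Hochschild cohomology in positive degrees. Briggs and Rubio y Degrassi showed that it preserves the restricted Lie structure there as well \cite{BR}. Degree zero is different: for blocks, invariance of the dimension of $\HH^0$ is equivalent to the conjecture \cite{LZZ}.

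The number $l(A)$ of simple modules of a block $A$ should be governed by its local structure, according to Alperin's weight conjecture. Puig showed that an equivalence whose bimodule has \emph{endopermutation source} preserves the local structure \cite{Puig}; see also \cite{Hu}. For a general bimodule the Brauer construction is not compatible with tensor products, and that method is unavailable. This raises a question: \emph{how much local information survives an arbitrary stable equivalence of Morita type, and does it determine $l(A)$?}

Call a Brauer pair $(E,e)$ \emph{elementary} if $E$ is a non-trivial elementary abelian $p$-group. The variety $V_A$ of $\HH^*(A)$ is stratified by the conjugacy classes of elementary pairs. For a chain $\sigma\colon (E_0,e_0)<\dots<(E_n,e_n)$ of such pairs in a block of $kG$, let $N_\sigma$ be its stabiliser in $G$, and put $|\sigma|=n$, $e_\sigma=e_n$ and $\rk\sigma=\rk E_0$.

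\begin{theorem}\label{localthm}
Let $A=kGb$ and $B=kHc$ be blocks of positive defect that are stably equivalent of Morita type, and let $\theta\colon V_A\to V_B$ be the induced isomorphism.
\begin{enumerate}
\item If $z$ lies in the stratum of $(E,e)$ and $\theta(z)$ lies in the stratum of $(E',e')$, then $l(kC_G(E)e)=l(kC_H(E')e')$.
\item The sum
\[
\sum_{\sigma}(-1)^{|\sigma|}\,\rk(\sigma)\; l(kN_\sigma e_\sigma),
\]
over the conjugacy classes of non-empty chains of elementary pairs, has the same value for $A$ and for $B$.
\end{enumerate}
\end{theorem}

We prove a version of (2) for every homogeneous closed subvariety of $V_A$, and this gives access to $l(A)$ itself. Fix a maximal Brauer pair $(D,e_D)$ and an integer $1\leq j\leq \rk D$. Consider the subgroups $F\leq D$ for which $(F,e_F)$ is conjugate to a subpair of every maximal elementary pair of rank at least $j$. The group $\Omega_1Z(D)$ is one of them. If one of these subgroups contains all the others, we call it the \emph{$j$-core} of the block.

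\begin{theorem}\label{ARthm}
Let $A$ and $B$ be blocks that are stably equivalent of Morita type, and suppose that both have a $j$-core for some $j$. Suppose also that each of the two blocks satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] its core or its defect group is normal in the ambient group;
\item[(b)] the blockwise weight conjecture holds for all subgroups of the ambient group.
\end{enumerate}
Then $l(A)=l(B)$.
\end{theorem}

Condition (b) holds for $p$-solvable groups \cite{Bar}. The recent preprint \cite{Op} asserts it for all finite groups; granting that result, the conditions (a) and (b) can be dropped. No proof below uses \cite{Op}.

\begin{corollary}\label{ARcor}
The Auslander--Reiten conjecture holds for stable equivalences of Morita type between blocks of the following kinds:
\begin{itemize}
\item blocks with a normal defect group that has a unique elementary abelian subgroup of maximal rank;
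\item blocks of $p$-solvable groups whose defect group has a unique elementary abelian subgroup of maximal rank, this subgroup being strongly closed;
\item for $p$ odd, blocks with a normal extraspecial defect group of order $p^{1+2n}$ and exponent $p$, and inertial index at most $p^n$.
\end{itemize}
\end{corollary}

For $p$ odd, the first item covers the defect groups $C_p\wr Q$ for every $p$-group $Q$. We do \emph{not} prove the conjecture for all blocks; Remark \ref{gap} describes what is missing.

The main idea is to restrict a bimodule on one side to a cyclic shifted subgroup, split the result according to its support, and count multiplicities modulo $p$. These numbers form a matrix, and tensor products of bimodules become products of matrices (Theorem \ref{keythm}). The proof deforms the action of the shifted subgroup through central elements. The later steps use familiar ideas: orbifold Euler characteristics \cite{AS}, their connection with the weight conjecture \cite{Th}, and the cancellation of chains of Kn\"orr and Robinson \cite{KR}.

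\tableofcontents

\noindent
{\bf Conventions.} The field $k$ is algebraically closed of characteristic $p>0$, groups are finite, and modules are finite dimensional. A bimodule is \emph{exact} if it is projective on each side. We write $\Sim\Lambda$ for the set of isomorphism classes of simple $\Lambda$-modules. A $kG$-$kH$-bimodule is a $G\times H$-module by the rule $(g,h)m=gmh^{-1}$.

\section{The Structure and Functoriality of Support Varieties}

\subsection{Rank varieties}
Let $H_G$ be the even cohomology ring of $G$ with coefficients in $k$, and let $V_G$ be its maximal ideal spectrum. The variety $V(X)\subseteq V_G$ of a module $X$ is defined by the kernel of $H_G\to\Ext^*_{kG}(X,X)$.

For $E$ elementary abelian we identify the points of $V_E$ with the vectors of $E\otimes k=J(kE)/J(kE)^2$, as in the theory of rank varieties. A class of degree $2n$ is then a polynomial function of degree $pn$. This fixes the action of $k^\times$ on all the varieties below. We write $x_v\in J(kE)$ for a lift of $v\in V_E$.

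Let $V_E^+$ be the set of vectors that lie in no $V_F$ with $F<E$. If $E\leq G$ and $v\in V_E^+$, then the stabiliser of $v$ in $G$ is $C_G(E)$. We use the following standard facts, for which see \cite[Chapter 5]{Ben}.

\begin{itemize}
\item The points of $V_G$ are the $G$-orbits on $\bigsqcup_E V_E^+$. We use the same letter for a vector and for its image in $V_G$.
\item A non-zero $v\in V_E$ lies in $V(X)$ if and only if $X$ is not free over $k[x_v]\cong k[t]/(t^p)$. This does not depend on the lift $x_v$.
\item Restriction takes varieties to their preimages, induction takes them to their images, and $V(X\otimes Y)=V(X)\cap V(Y)$. A module is projective exactly when its variety is contained in $\{0\}$.
\item If $V(X)\cap V(Y)=\{0\}$, then there are no non-zero stable maps $X\to Y$. The projectivised variety of an indecomposable module is connected \cite{Car}.
\end{itemize}

For a $kG$-$kH$-bimodule $M$ we have $V(M)\subseteq V_G\times V_H$. A non-zero pair $(v,w)$ lies in $V(M)$ exactly when the operator $m\mapsto x_vm-mx_w$ does not act freely. If $M$ is exact, then $V(M)$ meets the two axes only in the origin. Hence it is finite over $V_G$ and over $V_H$.

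\subsection{Functoriality}

\begin{lemma}\label{complemma}
Let $M$ be an exact $kG$-$kH$-bimodule and $M'$ an exact $kH$-$kL$-bimodule. If $(v,z)\in V(M\otimes_{kH}M')$, then there is $w\in V_H$ with $(v,w)\in V(M)$ and $(w,z)\in V(M')$.
\end{lemma}

\begin{proof}
Put $P=M\otimes_{kH}M'$. Tensoring with $M'$ and with $M$ gives ring homomorphisms from $\Ext^*(M,M)$ and $\Ext^*(M',M')$ to $\Ext^*(P,P)$. The two resulting actions of $H_H$ on $P$ agree, since both factor through the diagonal map $H_H\to\HH^*(kH)$. The images of $H_G$ and $H_L$ are central.

We therefore obtain a homomorphism $H_G\otimes H_H\otimes H_L\to\Ext^*(P,P)$ that kills the defining ideals of $V(M)$ and $V(M')$. So $V(P)$ lies in the closure of the projection of $V(M)\times_{V_H}V(M')$ to $V_G\times V_L$. This projection is finite, so its image is closed.
\end{proof}

\subsection{Bimodules supported on lines}\label{lines}
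Let $R=k[t]/(t^p)$, regarded as the group algebra of $C_p=\langle 1+t\rangle$. The variety of an exact $R$-$kH$-bimodule $U$ is finite over $V_{C_p}=k$, so it is a finite union of lines. Put
\[
\Supp U=\{w\in V_H : (1,w)\in V(U)\}.
\]
This is a finite set not containing $0$. By the connectedness theorem, $U$ is the direct sum of a projective bimodule and of bimodules $U_w$ with $\Supp U_w=\{w\}$, one for each $w\in\Supp U$. These summands are unique up to projectives. We set $U_w=0$ for all other $w$.

For a $kH$-module $Y$ we define
\[
\langle U,Y\rangle_w=\dim_k (U_w\otimes_{kH}Y) \bmod p\ \in\FF_p.
\]
This is well defined, because a projective bimodule contributes a free $R$-module.

The first lemma is an instance of the induction from centralisers used by Benson in \cite{Ben2}.

\begin{lemma}\label{indlemma}
Let $1\neq F\leq H$ be elementary abelian, let $w\in V_F^+$, and put $C=C_H(F)$.
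\begin{enumerate}
\item If $U'$ is an exact $R$-$kC$-bimodule with $\Supp U'\subseteq\{w\}$, then $w$ is not in the support of the $R$-$kC$-bimodule $U'\otimes_{kC}k[H\setminus C]$.
\item If $U$ is an exact $R$-$kH$-bimodule, then $U_w\cong (U|_C)_w\otimes_{kC}kH$ up to projective summands.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $C$ fixes $w$, the only vector representing the point $w\in V_C$ is $w$ itself. By the Mackey formula, the summand belonging to a double coset $ChC$ can therefore have only $h^{-1}wh$ in its support. This vector equals $w$ only if $h\in C$, which proves (1).

For (2), put $U'=(U|_C)_w$ and consider the natural map $U'\otimes_{kC}kH\to U\to U_w$. By (1), its restriction to $C$ is a stable isomorphism on the summands at $w$. So the support of its cone, restricted to $C$, does not contain $w$. Over $H$ the support of the cone is contained in $\{w\}$. Hence this support is empty, and the cone is projective.
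\end{proof}

The numbers $\langle U,Y\rangle_w$ do not change in a family whose support does not move.

\begin{lemma}\label{rigidlemma}
Let $U$ be a projective right $kH$-module. Let $t(s)$ be a polynomial in $s$ with coefficients in $\operatorname{End}_{kH}(U)$ such that $t(s)^p=0$. For $s\in k$, let $U(s)$ be the $R$-$kH$-bimodule on which $t$ acts by $t(s)$. Suppose that all the $U(s)$ are exact, with supports contained in one finite set $\Sigma$. Then $\langle U(s),Y\rangle_w$ is independent of $s$, for all $Y$ and $w$.
\end{lemma}

\begin{proof}
Choose $u\in H^2(C_p,k)$ with $u(1)=1$, and let $\xi\in H^{2n}(H,k)$ with $n\geq1$. Represent the inflations of $u^n$ and $\xi$ to $C_p\times H$ by maps $\hat u,\hat\xi\colon\Omega^{2n}k\to k$. Let $L$ be the kernel of $\hat u$, and let $\mathcal U=U\otimes k[s]$ be the total space of the family.

The variety of $L$ is $0\times V_H$, so every fibre of $L\otimes\mathcal U$ is projective. Hence $L\otimes\mathcal U$ is projective over $k[s][C_p\times H]$. The $k[s]$-split sequence
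\[
0\to L\otimes\mathcal U\to\Omega^{2n}k\otimes\mathcal U\xrightarrow{\hat u\otimes 1}\mathcal U\to0
\]
therefore has a section $\tau$. Put $\varphi=(\hat\xi\otimes1)\tau$. On each fibre, $\varphi$ represents the stable endomorphism $\xi u^{-n}$.

An $R$-endomorphism that factors through a free $R$-module has trace $0$ over $k$. Since $\tr(\psi^p)=\tr(\psi)^p$, every stably nilpotent $R$-endomorphism has trace $0$ too. The class $\xi-\xi(w)u^n$ vanishes on the variety of $U(s)_w$. So the diagonal entry of $\varphi-\xi(w)$ on that summand is stably nilpotent. This gives
\[
\tr\bigl(\varphi\otimes1\mid U(s)\otimes_{kH}Y\bigr)=\sum_{w\in\Sigma}\langle U(s),Y\rangle_w\,\xi(w).
\]
The left side is a polynomial in $s$. The right side takes only finitely many values, so it is constant. It is clearly constant for $\xi=1$ as well, and thus for every $\xi\in H_H$. The evaluations at the points of $\Sigma$ are linearly independent on $H_H$, and the lemma follows.
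\end{proof}

\subsection{Block varieties and Hochschild cohomology}\label{blockvar}
Let $A=kGb$ be a block with maximal Brauer pair $(D,e_D)$, fusion system $\F$ and source idempotent $i$. Let $H^*(\F)\subseteq H^*(D,k)$ be the ring of stable elements. We need three theorems of Linckelmann.

\begin{itemize}
\item There is a homomorphism of graded algebras $H^*(\F)\to\HH^*(A)$ such that a class and its image act in the same way on the bimodules $iA$ and $Ai$ \cite{L1}.
\item This homomorphism is an isomorphism modulo nilpotent elements \cite{L3}. We write $V_A$ for the common variety of the two even subrings.
\item The non-zero points of $V_A$ are the $G$-orbits of pairs $(v,e)$, where $(E,e)$ is an elementary $b$-Brauer pair and $v\in V_E^+$ \cite{L2}. The correspondence is given by the maps $V_E\to V_D\to V_A$ for $E\leq D$.
\end{itemize}

In particular, the irreducible components of $V_A$ are the images of the spaces $V_E$ for the maximal elementary pairs, and the image of $V_E$ has dimension $\rk E$.

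\section{Stable Equivalence of Morita Type}

Let $X_G$ be the variety of pairs $(v,S)$, where $v\in V_E^+$ for some elementary abelian $1\neq E\leq G$, and $S\in\Sim kC_G(E)$. It is a finite disjoint union of copies of the $V_E^+$. Put $W_G=X_G/G$. The group $k^\times$ acts on $W_G$ by scaling $v$.

For a block $A=kGb$, let $W_A\subseteq W_G$ be the part where $\Br_E(b)S=S$. Sending $S$ to its block gives a $k^\times$-equivariant map
\[
\pi_A\colon W_A\to V_A\setminus\{0\}.
\]
Its fibre over the orbit of $(v,e)$ is $\Sim kC_G(E)e$.

Let $M$ be an exact $kG$-$kH$-bimodule. Take $(v,S)\in X_G$ and $(w,T)\in X_H$, with $v\in V_E^+$ and $w\in V_F^+$. Choose a primitive idempotent $f_S\in kC_G(E)$ with $f_SS\neq0$. It commutes with $x_v$, so letting $t$ act as $x_v$ makes $f_SM$ an exact $R$-$kH$-bimodule. We define
\[
[M]\bigl((v,S),(w,T)\bigr)=\bigl\langle (f_SM)|_{C_H(F)},\,T\bigr\rangle_w\ \in\FF_p .
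\]

Two choices of $f_S$ are conjugate in $kC_G(E)$ and give isomorphic bimodules. Two choices of $x_v$ are joined by a line of lifts along which the support is constant. By Lemma \ref{rigidlemma} they give the same number. It follows that the entry depends only on the orbits of $(v,S)$ and $(w,T)$.

Thus $[M]$ is a matrix indexed by $W_G\times W_H$, with finitely many non-zero entries in each row and column. It is additive in $M$ and vanishes when $M$ is projective. Rescaling $t$ shows that it is invariant under the diagonal action of $k^\times$.

The next result is the central step of the paper.

\begin{theorem}\label{keythm}
The matrices $[M]$ have the following properties.
\begin{enumerate}
\item For a block $A$ of $kG$, the matrix $[A]$ is the diagonal projection onto $W_A$.
\item For composable exact bimodules, $[M\otimes_{kH}M']=[M]\,[M']$.
\end{enumerate}
\end{theorem}

\begin{proof}
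(1) Put $C=C_G(E)$. The bimodule $f_SkC$ has support $\{v\}$. Therefore $f_SkG=f_SkC\otimes_{kC}kG$ has support $\{v\}$ in $V_G$, and we need only consider entries with $w=v$.

By Lemma \ref{indlemma}(1), the summand of $(f_SkG)|_C$ at $v$ is $f_SkC$. The diagonal entry on this summand of right multiplication by $b$ is multiplication by $\Br_E(b)$. So the summand of $(f_SA)|_C$ at $v$ is $f_SkC\Br_E(b)$, up to projectives. Finally, $f_SkC\otimes_{kC}T=f_ST$ has dimension $1$ if $T\cong S$ and $0$ otherwise.

(2) Let $M'$ be a $kH$-$kL$-bimodule. Fix $(v,S)\in X_G$ and $(z,Q)\in X_L$, and let $C''$ be the stabiliser of $z$ in $L$. By Lemma \ref{indlemma}(2) we have, up to projective summands,
\[
f_SM\otimes_{kH}M'\cong\bigoplus_w U^w\otimes_{kC_w}M' .
\]
Here $w$ runs over vectors representing the points of $\Supp f_SM$, the group $C_w$ is the stabiliser of $w$ in $H$, and $U^w=((f_SM)|_{C_w})_w$.

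Fix one such $w\in V_F^+$, and write $C=C_w$ and $U=U^w$. It suffices to prove that
\begin{equation}\label{claim}
\bigl\langle U\otimes_{kC}M'|_{C''},Q\bigr\rangle_z
=\sum_{T\in\Sim kC}\dim(U\otimes_{kC}T)\;\bigl\langle f_TM'|_{C''},Q\bigr\rangle_z ,
\end{equation}
where $t$ acts on $f_TM'$ as $x_w$.

The element $x_w$ is central in $kC$. We may therefore deform the action of $t$ on $U$ by setting
\[
t(s)\,m=s\cdot tm+(1-s)\cdot mx_w\qquad(m\in U).
\]
This is a linear combination of two commuting $kC$-endomorphisms whose $p$th powers vanish. So $t(s)^p=0$, and we obtain bimodules $U(s)$ with $U(1)=U$.

We claim that each $V(U(s))$ lies on the line through $(1,w)$. Every point of $V_C$ comes from a vector $y\in V_{F'}$ with $F\leq F'\leq C$ elementary abelian. For $\alpha\in k$ we have
\[
\alpha\, t(s)m-mx_y=\alpha s\cdot tm-m\bigl(x_y-\alpha(1-s)x_w\bigr).
\]
Suppose that this operator does not act freely. The right side then shows that $(\alpha s,\,y-\alpha(1-s)w)$ is either zero or a point of $V(U)$. In both cases $y-\alpha(1-s)w=\alpha sw$, that is, $y=\alpha w$. This proves the claim.

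In particular every $U(s)$ is exact. By Lemma \ref{complemma}, the supports of the bimodules $U(s)\otimes_{kC}M'|_{C''}$ all lie in the finite set
\[
\{z'\in V_{C''} : (w,z')\in V(M'|_{C\times C''})\}.
\]
By Lemma \ref{rigidlemma}, we may therefore replace $U$ with $U(0)$ on the left side of \eqref{claim}.

As a right module, $U(0)$ is a direct sum of modules $f_TkC$ with multiplicities $\dim(U\otimes_{kC}T)$. The element $t$ acts on it by the central element $x_w$, so this is a decomposition of bimodules. Tensoring it with $M'$ gives \eqref{claim}.
\end{proof}

Now let $A=kGb$ and $B=kHc$ be blocks of positive defect. Suppose that the exact bimodules $M$ and $M'$ form a stable equivalence of Morita type. This means that $M\otimes_BM'\cong A$ and $M'\otimes_AM\cong B$ up to projective bimodules. The two ring homomorphisms
\[
\HH^*(A)\longrightarrow\Ext^*_{A\otimes B^{\rm op}}(M,M)\longleftarrow\HH^*(B)
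\]
are bijective in positive degrees; see \cite[Sections 2 and 3]{BR}. They induce a $k^\times$-equivariant isomorphism $\theta\colon V_A\to V_B$.

\begin{proposition}\label{fibreprop}
The matrix $[M]$ defines a $k^\times$-equivariant isomorphism between the permutation modules $\FF_pW_B$ and $\FF_pW_A$. For every $z\neq0$ in $V_A$, it restricts to an isomorphism
\[
\FF_p\,\pi_B^{-1}(\theta z)\cong\FF_p\,\pi_A^{-1}(z).
\]
\end{proposition}

\begin{proof}
By Theorem \ref{keythm}, the matrix $[M]=[A][M][B]$ is supported on $W_A\times W_B$, and $[M']$ is its inverse. It remains to show that a non-zero entry at $((v,S),(w,T))$ forces $\theta(v,e)=(w,e')$, where $e$ and $e'$ are the blocks of $S$ and $T$. The same argument then applies to $M'$.

Let $D,i,\F$ and $D',i',\F'$ be the data of Section \ref{blockvar} for the two blocks. After conjugating, we may assume that $(E,e)\leq(D,e_D)$ and $(F,e')\leq(D',e_{D'})$, with $E$ and $F$ fully centralised. Since the entry is non-zero, the summand of $f_SMe'$ at $w$ is not projective. So $(v,w)$ lies in the variety of the $E\times F$-module $eMe'$.

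Decompose $eb$ into primitive idempotents $\epsilon$ of $A^E$. If $\epsilon$ is not local, then $\epsilon Me'$ is relatively $E_1\times F$-projective for some $E_1<E$. Its variety then misses $(v,w)$, because $v\in V_E^+$. If $\epsilon$ is local, then it is conjugate in $A^E$ to an idempotent of $iA^Ei$, because $E$ is fully centralised \cite[Sections 6.4 and 8.7]{L4}. Arguing in the same way on the right, we find that $(v,w)\in V(iMi')$.

Let $\zeta\in H^*(\F)$ be homogeneous of positive even degree, and let $\zeta'\in H^*(\F')$ correspond to it under $\theta$. Sufficiently high $p$-power powers of $\zeta$ and $\zeta'$ act in the same way on $iMi'$. Hence $\zeta(v)=\zeta'(w)$, as required.
\end{proof}

Comparing dimensions proves Theorem \ref{localthm}(1).

\section{Stable Invariance of the Weighted Euler Characteristic}

The remaining statements are numerical, and for them we may assume that $k=\overline{\FF}_p$. Indeed, blocks, Brauer pairs, and simple and projective modules are defined over $\overline{\FF}_p$. A stable equivalence of Morita type with given discrete data is a point of a constructible set defined over that field. So if one exists over $k$, then one exists over $\overline{\FF}_p$.

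Write $\chi$ for the compactly supported $\ell$-adic Euler characteristic, and $L(g,X)$ for the Lefschetz number of an automorphism $g$ of finite order. The properties we use are listed in the appendix. For a $k^\times$-stable locally closed subvariety $W$ of some $W_G$, put
\[
\rho(W)=\sum_{\lambda\in k^\times}\chi(W^\lambda/k^\times).
\]
Only finitely many $\lambda$ have fixed points. Thus $\rho(W)$ is the Euler characteristic of $W/k^\times$, with each orbit weighted by the order of its stabiliser. It is additive over stable partitions of $W$.

\begin{theorem}\label{eulerthm}
In the situation of Proposition \ref{fibreprop}, every homogeneous closed subvariety $Z\subseteq V_A$ satisfies
\[
\rho(\pi_A^{-1}Z)=\rho(\pi_B^{-1}\theta Z).
\]
\end{theorem}

\begin{proof}
Choose homogeneous functions $h_1,\dots,h_m$ of positive degree on $V_A$ with no common zero other than $0$. By additivity we may replace $Z$ by the piece on which $h_1,\dots,h_{a-1}$ vanish and $h_a$ does not.

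Let $Z_1$ be the slice of this piece where $h_a=1$, and let $W_1=\pi_A^{-1}Z_1$. The stabiliser $\mu$ of $h_a$ in $k^\times$ is cyclic of order prime to $p$. Each $k^\times$-orbit in $\pi_A^{-1}Z$ meets $W_1$ in one $\mu$-orbit. Hence
\[
\rho(\pi_A^{-1}Z)=\sum_{\lambda\in\mu}\chi(W_1^\lambda/\mu)
=\frac1{|\mu|}\sum_{\lambda,\nu\in\mu}\chi\bigl(W_1^{\langle\lambda,\nu\rangle}\bigr).
\]
Each group $\langle\lambda,\nu\rangle$ has a single generator $\kappa$, and the corresponding term equals $L(\kappa,W_1)$. The same formula holds for $W_1'=\pi_B^{-1}\theta Z_1$. So it suffices to prove that $L(\kappa,W_1)=L(\kappa,W_1')$ for all $\kappa\in\mu$.

Choose a finite field $\FF_q\supseteq\mu$ over which $M$, $\theta$, $Z_1$, and all the simple modules and idempotents involved are defined. Let $\Phi$ be its Frobenius map. By transport of structure, $[M]$ is invariant under $\Phi$.

For $n\geq1$ put $\gamma=\Phi^n\kappa$. Over a point of $Z_1$ fixed by $\gamma$, the fibres of $W_1$ and $W_1'$ are finite $\langle\gamma\rangle$-sets. Their permutation modules over $\FF_p$ are isomorphic, by Proposition \ref{fibreprop}. A finite set with an action of a cyclic group is determined by its permutation module over any field \cite{Kov}. So the two fibres have equally many $\gamma$-fixed points.

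Therefore $\Phi^n\kappa$ has equally many fixed points on $W_1$ and on $W_1'$, for every $n\geq1$. These numbers determine the Lefschetz number of $\kappa$.
\end{proof}

\subsection{Chains of Brauer pairs}
Let $N$ be a group with a non-trivial normal elementary abelian $p$-subgroup $E$. Let $e$ be a central idempotent of $kN$; it necessarily lies in $kC_N(E)$. Put
\[
W(N,E,e)=\{(v,S) : 0\neq v\in V_E,\ S\in\Sim kC_N(v)e\}/N .
\]
The following formula is proved in the appendix.

\begin{proposition}\label{normalprop}
We have $\rho(W(N,E,e))=\rk(E)\cdot l(kNe)$.
\end{proposition}

Let $\C$ be a $G$-stable set of elementary $b$-Brauer pairs that is closed under passing to elementary subpairs. The strata of these pairs, together with $0$, form a homogeneous closed subvariety $Z_\C$ of $V_A$.

\begin{proposition}\label{chainprop}
We have
\[
\rho(\pi_A^{-1}Z_\C)=\sum_\sigma(-1)^{|\sigma|}\,\rk(\sigma)\;l(kN_\sigma e_\sigma),
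\]
where $\sigma$ runs over the $G$-orbits of non-empty chains in $\C$.
\end{proposition}

\begin{proof}
By Proposition \ref{normalprop}, the right side equals $\sum_\sigma(-1)^{|\sigma|}\rho(W(N_\sigma,E_0,e_\sigma))$. The disjoint union of these varieties consists of the $G$-orbits of triples $(\sigma,v,S)$, where $v\in V_F^+$ for some $1\neq F\leq E_0$, and $S\in\Sim k(N_\sigma\cap C_G(F))e_\sigma$.

If $F\neq E_0$, add to $\sigma$ the unique subpair of $(E_0,e_0)$ with first component $F$. If $F=E_0$ and $|\sigma|>0$, delete the first term of $\sigma$. These two operations are mutually inverse and $G\times k^\times$-equivariant. They change the parity of $|\sigma|$, and they change neither $N_\sigma\cap C_G(F)$ nor $e_\sigma$.

The corresponding contributions therefore cancel. What remains are the triples with $|\sigma|=0$ and $F=E_0$, and their orbits form $\pi_A^{-1}Z_\C$.
\end{proof}

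Taking $\C$ to be the set of all elementary pairs and applying Theorem \ref{eulerthm} proves Theorem \ref{localthm}(2).

\section{Applications in Modular Representation Theory}

\subsection{The number of simple modules}
We first record how the weight conjecture enters.

\begin{lemma}\label{weightlemma}
Let $K$ be a normal subgroup of the fusion system $\F$ of $kGb$, and put $N=N_G(K,e_K)$. If the weight conjecture holds for $kGb$ and for $kNe_K$, then $l(kGb)=l(kNe_K)$.
\end{lemma}

\begin{proof}
The weights of $b$ are counted by the projective simple modules of the algebras $k[N_G(Q,e_Q)/Q]\bar e_Q$. Here $Q$ runs over the classes of $\F$-centric radical subgroups; see \cite[Part IV]{AKO}.

Each such $Q$ contains $K$ \cite[Proposition I.4.5]{AKO}. Since $K$ is strongly closed, we have $N_G(Q,e_Q)\leq N$. The block $kNe_K$ has fusion system $N_\F(K)=\F$. So the two blocks have equally many weights.
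\end{proof}

\begin{proof}[Proof of Theorem \ref{ARthm}]
If the defect group $D$ is normal in $G$, we replace $A$ by the Morita equivalent block $kN_G(D,e_D)e_D$, which has the same fusion system. We treat $B$ likewise.

Let $K$ be the $j$-core of $A$. It is elementary abelian, and it is non-trivial because it contains $\Omega_1Z(D)$. The family of subgroups defining $K$ is closed under subgroups and $\F$-conjugation, so $K$ is strongly closed. Being abelian, it is normal in $\F$ \cite[Corollary I.4.7]{AKO}. After the replacement just made, (a) therefore means that $K$ is normal in $G$.

Let $\C$ consist of the conjugates of the elementary subpairs of $(K,e_K)$. By the definition of the core, $Z_\C$ is the intersection of the irreducible components of $V_A$ of dimension at least $j$. This description is preserved by $\theta$. Also $\dim Z_\C=\rk K$, so the two cores have the same rank. By Theorem \ref{eulerthm}, it now suffices to prove
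\begin{equation}\label{final}
\rho(\pi_A^{-1}Z_\C)=\rk(K)\cdot l(A),
\end{equation}
since the same proof will apply to $B$.

Suppose that $K$ is normal in $G$. Then $\C$ consists of all the $b$-Brauer pairs $(F,e)$ with $1\neq F\leq K$, and $\Br_F(b)=b$ for these $F$. So $\pi_A^{-1}Z_\C=W(G,K,b)$, and \eqref{final} is Proposition \ref{normalprop}.

Suppose instead that (b) holds, and put $N=N_G(K,e_K)$. Since $K$ is normal in $\F$, the $G$-orbits of chains in $\C$ correspond to the $N$-orbits of chains of non-trivial subgroups of $K$.

Choose a fully normalised representative $\sigma$ of such an orbit. The fusion system of $kN_\sigma e_\sigma$ is the normaliser of $\sigma$ in $\F$ \cite[Section IV.3]{AKO}. The subgroup $K$ centralises the terms of $\sigma$, and every morphism of $\F$ extends to $K$. So $K$ is normal in this fusion system too. Lemma \ref{weightlemma} gives
\[
l(kN_\sigma e_\sigma)=l(k(N_\sigma\cap N)e_K).
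\]
The sum in Proposition \ref{chainprop} is thus the same for $A$ as for the block $kNe_K$ and the subgroups of $K$. By the previous case it equals $\rk(K)\cdot l(kNe_K)$. One more application of Lemma \ref{weightlemma} gives \eqref{final}.
\end{proof}

\subsection{Blocks with a core}
Stably equivalent blocks as above have defect groups of the same rank $r=\dim V_A$. The next two examples have an $r$-core, so they prove Corollary \ref{ARcor}.

\begin{example}
Suppose that $D$ has a unique elementary abelian subgroup $E$ of rank $r$, and that $E$ is strongly closed. The second condition is automatic when $D$ is normal. The subgroups of $D$ that are $\F$-conjugate into $E$ are then exactly the subgroups of $E$. So $E$ is the $r$-core.

For instance, let $p$ be odd and let $D=C_p\wr Q$, with base group $E$. Suppose that $X\leq D$ is elementary abelian, with non-trivial image $\bar X$ in $Q$. Then $\rk X\leq\rk\bar X+|Q|/|\bar X|<|Q|$. So $E$ is the unique elementary abelian subgroup of maximal rank.
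\end{example}

\begin{example}
Let $p$ be odd, and let $D$ be normal and extraspecial of order $p^{1+2n}$ and exponent $p$. Its maximal elementary abelian subgroups are the preimages of the Lagrangian subspaces of $D/Z(D)$. There are $p^n+1$ Lagrangian subspaces that pairwise meet in zero.

If the inertial index is at most $p^n$, then the $\F$-conjugates of a non-central element have at most $p^n$ images in $D/Z(D)$. They therefore miss one of these subspaces. So $Z(D)$ is the $r$-core.
\end{example}

\begin{remark}\label{gap}
In the form given by Kn\"orr and Robinson \cite{KR}, the weight conjecture says that
\[
l(A)=\sum_\sigma(-1)^{|\sigma|}\,l(kN_\sigma e_\sigma).
\]
Granting it, the Auslander--Reiten conjecture for stable equivalences of Morita type between blocks amounts to removing the factor $\rk(\sigma)$ from Theorem \ref{localthm}(2). A core lets us do this, because it is a normal subgroup whose variety can be recognised inside $V_A$. We do not know how to remove the factor in general.
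\end{remark}

\appendix
\section{The Weighted Euler Characteristic of a Linear Action}

Here we prove Proposition \ref{normalprop}. The action of $N$ on $V_E$ may be wildly ramified, so we cannot simply integrate the number of points in a fibre.

We use the following properties of Lefschetz numbers on quasi-projective varieties over $\overline{\FF}_p$; see \cite[Section 3]{DL} and \cite[Section 7.1]{Carter}.

\begin{itemize}
\item The number $L(g,X)$ is an integer, and it is additive over $g$-stable partitions of $X$ into locally closed subvarieties.
\item If $X$ and $g$ are defined over $\FF_q$, then $L(g,X)$ is determined by the numbers of fixed points of $\Phi^ng$ for $n\geq1$. In particular, bijective morphisms preserve $\chi$.
\item If a finite group $N$ acts on $X$, then $\chi(X/N)=\frac1{|N|}\sum_{g\in N}L(g,X)$.
\item If $g=su$ is the decomposition of $g$ into its $p'$-part and its $p$-part, then $L(g,X)=L(u,X^s)$.
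\item If $g$ acts linearly on a vector space $V$, then $L(g,\mathbb P(V))=\dim V$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{normalprop}]
Put $Y=\mathbb P(V_E)$. To a line $y\in Y$ we attach three things: the smallest subgroup $F\leq E$ with $y\subseteq V_F$, the stabiliser of $y$ in $N$, and the character by which this stabiliser acts on $y$.

Partition $Y$ into the locally closed sets $Y_i$ on which these data are constant. These sets are permuted by $N$. Write $N_i$ and $\vartheta_i$ for the stabiliser and the character on $Y_i$, and put $C_i=\ker\vartheta_i$. The group $N_i/C_i$ is cyclic of order prime to $p$.

Let $\Omega_i$ be the set of $N_i$-orbits of pairs $(S,\lambda)$, where $S\in\Sim kC_ie$ and $\lambda\in\vartheta_i(\operatorname{Stab}_{N_i}S)$. Consider the two $N$-varieties
\[
X'=\bigsqcup_iY_i\times\Omega_i
\qquad\text{and}\qquad
X=\bigsqcup_iY_i\times\Sim kN_ie .
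\]
By the definition of $\rho$, we have $\rho(W(N,E,e))=\chi(X'/N)$.

\medskip\noindent
\emph{Step 1: $\chi(X'/N)=\chi(X/N)$.} Suppose that $g=su$ stabilises $Y_i$ and that $L(g,Y_i)\neq0$. It suffices to show that $g$ has equally many fixed points on $\Omega_i$ and on $\Sim kN_ie$.

Since $L(g,Y_i)=L(u,Y_i^s)$, the element $s$ fixes a point of $Y_i$. So $s$ lies in $N_i$ and acts trivially on both sets.

Both sets map $u$-equivariantly onto the set of $N_i$-orbits on $\Sim kC_ie$. By Clifford theory, the two fibres over the orbit of $S$ have the same size, namely $|\operatorname{Stab}_{N_i}S:C_i|$. Suppose that $u$ fixes this orbit. It then fixes the fibre in $\Omega_i$ pointwise.

The fibre in $\Sim kN_ie$ is a homogeneous space for the abelian $p'$-group of characters of $N_i/C_i$. The element $u$ commutes with this group, because it fixes the faithful character $\vartheta_i$. So $u$ acts on the fibre by a translation. Having $p$-power order, it acts trivially. This completes Step 1.

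\medskip\noindent
\emph{Step 2: $\chi(X/N)=\rk(E)\cdot l(kNe)$.} Let $\hat e=\sum_x\hat e(x)x$ be the lift of $e$ to a central idempotent over a splitting ring of characteristic zero. It is supported on $C_N(E)$. Write $[a,g]=aga^{-1}g^{-1}$, and use the subscript $p'$ for sets of $p$-regular elements.

Let $N'$ be a subgroup containing $C_N(E)$, and let $g\in N$ normalise it. The span of the $p$-regular class sums of $N'$ has a basis given by the projective indecomposable characters. On this span, compose conjugation by $g$ with multiplication by $\hat e$. Computing the trace of this operator in two ways gives
\begin{equation}\label{trace}
\bigl|(\Sim kN'e)^g\bigr|=\frac1{|N'|}\sum_{h\in N'}\ \sum_{a\in N'_{p'}}\hat e([a,gh]).
\end{equation}
We apply this with $N'=N_i$. Since $N_i$ acts trivially on $Y_i$, the sum over $h$ can be absorbed into the sum over $g$. We obtain
\[
\chi(X/N)=\frac1{|N|}\sum_{g\in N}\ \sum_{a\in N_{p'}}\hat e([a,g])
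\sum_{i\,:\ a\in N_i,\ gY_i=Y_i}L(g,Y_i).
\]

If $\hat e([a,g])\neq0$, then $a$ and $g$ commute on $V_E$. In that case $g$ preserves $Y^a$, which is the union of the $Y_i$ with $a\in N_i$. The inner sum is then $L(g,Y^a)$.

Since $a$ is $p$-regular, $V_E$ is the direct sum of its eigenspaces. The variety $Y^a$ is the disjoint union of their projectivisations, and $g$ preserves each of them. So $L(g,Y^a)=\rk E$. Therefore
\[
\chi(X/N)=\frac{\rk E}{|N|}\sum_{g\in N}\ \sum_{a\in N_{p'}}\hat e([a,g])=\rk(E)\cdot l(kNe),
\]
where the last equality is \eqref{trace} for $N'=N$.
\end{proof}

\end{document}
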